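\documentclass[a4paper,11pt]{amsart}

\usepackage{a4wide}
\usepackage{amssymb}

\newcommand{\Sg}{\mathcal{S}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\nuu}{\nu^{(U)}}
\newcommand{\nul}{\nu^{(L)}}
\newcommand{\nun}{\nu^{(N)}}
\newcommand{\cayley}[4]{\begin{array}{c|cc} &1&2\\ \hline 1&#1&#2\\ 2&#3&#4\end{array}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{The shape of random finite semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A semigroup is $3$-nilpotent if all products of three elements coincide. We prove the long-standing conjecture that almost all finite semigroups have this property, whether they are counted as multiplication tables or up to isomorphism. The proportion of exceptions of order $n$ is $n^{-2n+o(n)}$. Asymptotic formulas for the numbers of semigroups, monoids and categories follow. We then count and describe the exceptions: if $s_n$ is the number of semigroups of order $n$ up to isomorphism, then asymptotically $ns_{n-1}$ of them are not $3$-nilpotent, $2s_{n-1}\log n$ are not nilpotent, and $n^2s_{n-1}/(2\log n)$ have a nontrivial automorphism.
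\end{abstract}

\maketitle

\section{Introduction}

A finite semigroup is a square multiplication table that obeys the associative law. Two tables are isomorphic if renaming the elements turns one into the other. Figure~\ref{fig:two} lists the possibilities for two elements.

\begin{figure}[h!]
$$\cayley1111\qquad\cayley1112\qquad\cayley1122\qquad\cayley1212\qquad\cayley1221$$
\caption{The five semigroups of order $2$, up to isomorphism.}\label{fig:two}
\end{figure}

Write $\Sg_n$ for the set of associative operations on $[n]=\{1,\ldots,n\}$. The numbers $\sigma_n=|\Sg_n|$ begin with
$$1,\ 8,\ 113,\ 3492,\ 183732,\ 17061118,\ 7743056064,$$
and the numbers $s_n$ of isomorphism classes with
$$1,\ 5,\ 24,\ 188,\ 1915,\ 28634,\ 1627672,$$
see \cite[A023814, A027851]{oeis}. The \emph{weight} of a set $\C\subseteq\Sg_n$ is
$$w(\C)=\sum_{S\in\C}|\Aut S|.$$
If $\C$ is closed under isomorphism, it consists of $w(\C)/n!$ classes. A semigroup is \emph{rigid} if its automorphism group is trivial.

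A semigroup is \emph{$k$-nilpotent} if all products of $k$ elements are equal, and \emph{nilpotent} if this holds for some $k$. The $3$-nilpotent ones are easy to construct. Split $[n]$ into nonempty sets $A$ and $B$, and choose an element $z\in B$ and a map $f:A\times A\to B$. Put $xy=f(x,y)$ for $x,y\in A$, and let every other product be $z$. The number of such \emph{triples} $(B,z,f)$ is
$$L_n=\sum_{t=1}^{n-1}\binom nt\,t^{1+(n-t)^2}.$$
Call a triple \emph{full} if the image of $f$ contains $B\setminus\{z\}$. For $n\ge2$, every $3$-nilpotent $S\in\Sg_n$ comes from exactly one full triple, in which $B$ is the set $SS$ of all products. The number of triples that are not full is at most
\begin{equation}\label{eq:notfull}
\sum_{t}\binom nt\,t\,(t-1)^{1+(n-t)^2}=nL_{n-1}.
\end{equation}

In 1976, Kleitman, Rothschild and Spencer \cite{krs} asserted that almost all elements of $\Sg_n$ are $3$-nilpotent, so that $\sigma_n\sim L_n$. Their argument is generally regarded as incomplete, and we are not aware of a complete one. The statement appears as folklore in the work of Distler and Mitchell \cite{dm}, and as a belief supported by strong evidence in that of Dolinka, FitzGerald and Mitchell \cite{dfm}. The evidence comes from computer enumeration, which has reached order $10$ \cite{djkk}. The $3$-nilpotent semigroups themselves are well understood: there are exact formulas for their number \cite{dm,dfm}, and almost all of them are rigid \cite{grillet}. The corresponding conjecture for groups, that almost all finite groups are $2$-groups of class two, was recently proved by Su and Xia \cite{suxia} and by Li and Qiao \cite{liqiao}.

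In this paper we prove the conjecture for semigroups, with the best possible exponent in the error term. We follow an idea that Konvalinka and Wagner \cite{kw} used for tanglegrams. They count unlabelled objects as labelled ones weighted by their automorphisms, and show that only the simplest local involutions contribute to this weight. The uniform measure is then close in total variation to an explicit model, and rare events can be transferred as well. For tanglegrams the involutions are flips of cherries; for semigroups they turn out to be exchanges of two generators. Our additional difficulty is that the labelled objects are not explicit either. We therefore need a second comparison, between semigroups and tables with independent entries.

We consider three probability measures on the isomorphism classes of semigroups of order $n$. The first, $\nuu_n$, is uniform. The second, $\nul_n$, is induced by a uniformly random element of $\Sg_n$, and the third, $\nun_n$, by a uniformly random triple. Their total variation distances are $d(\nu,\nu')=\max_{\C}|\nu(\C)-\nu'(\C)|$.

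\begin{theorem}\label{thm:main}
Any two of the measures $\nuu_n,\nul_n,\nun_n$ are at total variation distance at most $n^{-2n+o(n)}$. Under each of them, a semigroup is $3$-nilpotent and rigid with probability at least $1-n^{-2n+o(n)}$, and we have
$$\sigma_n=L_n\big(1+O(n^{-2n+o(n)})\big),\qquad s_n=\frac{L_n}{n!}\big(1+O(n^{-2n+o(n)})\big).$$
Moreover, $\nuu_n(\C)\le e^{O(n)}\nul_n(\C)+n^{-9n}$ uniformly over all sets $\C$ of classes.
\end{theorem}

The proof is given in Section~\ref{sec:proof} and assumes no result of \cite{krs}. Section~\ref{sec:conseq} contains applications, among them the fact that almost every finite category has a single object. In Section~\ref{sec:exc} we describe the semigroups that fail to be $3$-nilpotent or rigid. This shows that the exponent $2n$ cannot be improved, and it yields the second terms of both expansions:
\begin{equation}\label{eq:second}
\sigma_n=L_n+(1+o(1))\,n^2L_{n-1},\qquad s_n=\frac{L_n}{n!}+(1+o(1))\,\frac{n^2}{4\log n}\cdot\frac{L_{n-1}}{(n-1)!}.
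\end{equation}

\section{Proof of the main result}\label{sec:proof}

Throughout, $n$ is large and logarithms are natural. We use the Chernoff bounds
\begin{equation}\label{eq:chernoff}
\Prob(Y\le\mu/2)\le e^{-\mu/8},\qquad \Prob(Y\ge y)\le(e\mu/y)^y\quad(y>0)
\end{equation}
for a sum $Y$ of independent indicator variables with mean $\mu$. All counts will be compared with
$$M_n=\max_{1\le t<n}t^{(n-t)^2}.$$
Clearly $M_n\le L_n\le n2^nM_n$. Varying $f$ for fixed $B$ and $z$ also shows that $M_n\le\sigma_n$.

\begin{lemma}\label{lem:M}
We have $\log M_n=n^2(\log n-\log\log n+O(1))$ and $M_{n+1}/M_n=n^{2n+o(n)}$. For each $\epsilon>0$ there is an $\eta>0$ such that $t^{(n-t)^2}\le e^{-\eta n^2}M_n$ for all $1\le t<n$ with $|t-n/(2\log n)|\ge\epsilon n/\log n$.
\end{lemma}

\begin{proof}
The function $\phi(t)=(n-t)^2\log t$ has derivative $(n-t)\big((n-t)/t-2\log t\big)$, so it is unimodal on $[1,n]$. Uniformly for $\theta$ in compact subsets of $(0,\infty)$,
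$$\phi(\theta n/\log n)=n^2\big(\log n-\log\log n+\log\theta-2\theta+o(1)\big).$$
Since $\log\theta-2\theta$ has its only maximum at $\theta=\frac12$, the first and last claims follow. If $t$ and $t'$ attain $M_n$ and $M_{n+1}$, then both are asymptotic to $n/(2\log n)$, and
$t^{2(n-t)+1}\le M_{n+1}/M_n\le (t')^{2(n-t')+1}$.
\end{proof}

For every $S\in\Sg_n$, fix a generating set $A$ that is minimal under inclusion. Put $B=[n]\setminus A$, $a=|A|$ and $t=|B|$. We call the elements of $A$ \emph{generators} and those of $B$ \emph{letters}. By minimality, a product of generators is either a letter or one of its own factors. Thus the multiplication restricts to a \emph{table} on $A$, by which we mean from now on a map $(x,y)\mapsto xy$ on $A\times A$ with $xy\in B\cup\{x,y\}$. Counting by means of a minimal generating set is also the starting point of \cite{krs}.

Row $x$ of a table has the entry $xv$ in position $v$, and column $y$ has the entry $vy$ in position $v$. A \emph{line} is a row or a column. Every notion for rows has a \emph{dual} for columns, obtained by reversing all products.

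\begin{lemma}\label{lem:adm}
There is a constant $\gamma\ge4$ such that all but at most $e^{-n^2}M_n$ elements of $\Sg_n$ satisfy
\begin{equation}\label{eq:adm}
\frac{n}{\gamma\log n}\le t\le\frac{\gamma n}{\log n}.
\end{equation}
\end{lemma}

\begin{proof}
A semigroup is determined by the left multiplications by its generators. Hence a given $A$ belongs to at most $q^{a^2}n^{at}$ semigroups, where $q=\min(t+2,n)$. Write $q=\theta n/\log n$. Using $a^2\ge n^2-2nt$ and $t\log(n/q)\le n$, we find
\begin{align*}
a^2\log q+at\log n&=an\log n-a^2\log(n/q)\le n^2\log q-nt\log n+2n^2\\
&\le n^2\big(\log n-\log\log n+\log\theta-\theta+O(1)\big).
\end{align*}
There are at most $2^n$ sets $A$, and $\log\theta-\theta\to-\infty$ as $\theta\to0$ or $\theta\to\infty$. The claim now follows from Lemma~\ref{lem:M}.
\end{proof}

Call $A$ \emph{admissible} if \eqref{eq:adm} holds. In that case
$$a\sim n,\qquad t=n^{1-o(1)},\qquad t!\le n^t=e^{O(n)},\qquad a^2/t=\Theta(n\log n).$$
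A uniformly random table on $A$ has independent entries. An entry takes any given value with probability at most $1/t$, and any given letter with probability at least $1/(t+2)$.

We next show that a table extends to many semigroups only if it is very unlikely. This is measured by three parameters.
\begin{itemize}
\item Row $x$ is \emph{neutral} if $xv=v$ for at least $a/2$ generators $v$. Let $\kappa_1$ be the number of neutral lines.
\item Put $m=\lceil n^{3/4}\rceil$, and fix $\lfloor a/m\rfloor$ disjoint $m$-element subsets $U_i$ of $A$. Let $\kappa_2$ be the minimum, over all $i$ and $j$, of the number of letters that do not occur in the square $U_i\times U_j$.
\item Suppose that row $x$ is not neutral. A set $D\subseteq B$ with $|D|\le t/2$ is \emph{closed} for this row if there are no $v,v',w\in A$ with
$$xv=xv',\qquad vw\in D,\qquad v'w\in B\setminus D.$$
Let $\kappa_3$ be the largest size of a set that is closed for some line, or $0$ if there is none.
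\end{itemize}
Put $\kappa=\max(\kappa_1,\kappa_2,\kappa_3)$. In the second part of the next lemma, a small set of generators is made to produce all letters. This device goes back to Sims's enumeration of $p$-groups \cite{sims}.

\begin{lemma}\label{lem:kappa}
There are constants $c_1,c_2>0$ such that the following hold for every admissible $A$.
\begin{enumerate}
\item A random table satisfies $\Prob(\kappa\ge k)\le n^{-c_1kn}$ for all integers $k\ge1$.
\item A given table belongs to at most $e^{c_2(\kappa+1)n}$ semigroups.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A row is neutral with probability at most $2^at^{-a/2}$. The rows are independent, and so are the columns. Hence $\Prob(\kappa_1\ge k)\le2(n2^at^{-a/2})^{k/2}$.

A given square misses at least $k$ letters with probability at most $t^ke^{-km^2/(t+2)}\le e^{-km^2/(2t)}$. The squares are independent, so $\Prob(\kappa_2\ge k)\le e^{-ka^2/(3t)}$.

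For $\kappa_3$, condition on row $x$ and suppose that it is not neutral. More than $a/2$ of its entries lie in $B\cup\{x\}$. So we can select at least $(a/2-t-2)/2\ge a/5$ disjoint pairs $(v,v')$ in $A\setminus\{x\}$ with $xv=xv'$. Let $|D|=i\le t/2$. For each selected pair and each $w\in A$, the event that $vw\in D$ and $v'w\in B\setminus D$ has probability at least $i/(3t)$. These events are independent. Therefore
$$\Prob(\kappa_3\ge k)\le\sum_{i\ge k}2a\,t^ie^{-ia^2/(15t)}.$$
As $a^2/t=\Theta(n\log n)$, the three bounds give (1).

(2) Let $S$ be a semigroup with the given table, and suppose that row $x$ is not neutral. Consider the fibres of the map $b\mapsto xb$ on $B$. Since $xv=xv'$ implies $x(vw)=x(v'w)$, every union of fibres with at most $t/2$ elements is closed. Let $D_x$ be the complement in $B$ of a largest fibre, and let $\alpha(x)$ be the value on that fibre. If $|D_x|\le t/2$, then $D_x$ is closed. Otherwise all fibres have fewer than $t/2$ elements, so some union of fibres has between $t/4$ and $t/2$ elements, and $t\le4\kappa$. In both cases,
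\begin{equation}\label{eq:alpha}
xb=\alpha(x)\quad\text{for all }b\in B\setminus D_x,\qquad |D_x|\le4\kappa.
\end{equation}

Fix a square $U_i\times U_j$ that misses only $\kappa_2$ letters. A shortest expression of a missing letter $b$ as a product of generators gives $b=xb'$, where $x\in A$ and $b'$ has a shorter expression. For each missing letter, add $x$ to $U_i\cup U_j$, and add $b'$ too if it is a generator. The resulting set $U\subseteq A$ has at most $2\kappa$ added elements. By induction on the length of a shortest expression, every letter is a product of elements of $U$.

We claim that $S$ is determined by the table, the set $U$, and the products $ub$ with $u\in U$, $b\in B$. These data give the left multiplication by each $u\in U$ on all of $[n]$, and hence the left multiplication by each letter. In particular all products $sv$ with $s\in[n]$ and $v\in A$ are known. The remaining products have the form $xb$ with $x\in A$ and $b=u_1\cdots u_r$, and they can be evaluated from left to right.

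There are at most $2^n$ choices for $U$. If $u\in U$ is an added element or has a neutral row, we allow all $n^t=e^{O(n)}$ maps $b\mapsto ub$. This concerns at most $3\kappa$ elements. For each of the at most $2m$ others, \eqref{eq:alpha} leaves at most $n(n^2+1)^{4\kappa}$ maps. The product of these bounds is $e^{O((\kappa+1)n)}$.
\end{proof}

This lets us transfer sufficiently rare events from random tables to semigroups.

\begin{lemma}\label{lem:transfer}
Suppose that a property of tables has probability at most $p$ for every admissible $A$. Then at most $(pn^{5n}+n^{-10n})M_n$ elements of $\Sg_n$ have an inadmissible $A$ or a table with this property.
\end{lemma}

\begin{proof}
There are at most $(t+2)^{a^2}\le M_{n+2}=n^{4n+o(n)}M_n$ tables on $A$. By Lemma~\ref{lem:kappa}, the number of semigroups with admissible $A$ and $\kappa>k_0$ is at most
$$2^nM_{n+2}\sum_{k>k_0}n^{-c_1kn}e^{c_2(k+1)n}\le n^{-11n}M_n$$
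if $k_0$ is a large enough constant. Among those with $\kappa\le k_0$, at most $2^nM_{n+2}\,p\,e^{c_2(k_0+1)n}\le pn^{5n}M_n$ have the property. Lemma~\ref{lem:adm} accounts for the rest.
\end{proof}

Put $\omega=\sqrt{\log\log n}$ and $\Lambda=n\log n/\omega$. A letter is \emph{heavy} if it occurs more than $\Lambda$ times in the table, and \emph{light} otherwise. Given a constant $K$, we call a semigroup \emph{tame} if $A$ is admissible and the table satisfies the following conditions and their duals.
\begin{enumerate}
\item[(T1)] $\kappa\le K$.
\item[(T2)] There is a set of \emph{typical} generators, omitting at most $K$ elements of $A$, with two properties. If $v$ is typical and $F$ is a set of at most $\log n$ letters, then fewer than $a/4$ entries of row $v$ lie in $A\cup F$. The rows of two distinct typical generators agree in fewer than $a/4$ positions.
\item[(T3)] In any set of at least $a/2$ rows, all but at most $K$ letters occur more than $\Lambda$ times.
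\item[(T4)] If $D$ is closed for row $x$, $|D|\le K$, and $xv=v$ for at most $t$ generators $v$, then all letters of $D$ are light.
\item[(T5)] A permutation $\pi$ of $[n]$ with $\pi(A)=A$ and $\pi(xy)=\pi(x)\pi(y)$ for all $x,y\in A$ moves at most $K$ generators.
\end{enumerate}

\begin{lemma}\label{lem:tame}
For a suitable constant $K$, the semigroups that are not tame have total weight at most $n^{-9n}M_n$. Furthermore, uniformly over all $\C\subseteq\Sg_n$,
\begin{equation}\label{eq:weight}
w(\C)\le e^{O(n)}|\C|+n^{-9n}M_n.
\end{equation}
\end{lemma}

\begin{proof}
We show that a random table violates each condition with probability at most $n^{-16n}$ if $K$ is large. For (T1), this is Lemma~\ref{lem:kappa}.

A given row violates the first requirement of (T2) with probability at most
$$(t+1)^{\log n}\,2^a\Big(\frac{\log n+2}{t}\Big)^{a/4}\le n^{-n/5}.$$
A given pair of rows violates the second with probability at most $2^at^{-a/4}\le n^{-n/5}$. So the probability of $k$ bad rows or $k$ disjoint bad pairs is at most $2(n^2n^{-n/5})^k$. To obtain the typical generators, discard the bad rows and a maximal family of disjoint bad pairs, and do the same for columns.

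For (T3), fix the set of rows and $K$ letters, which can be done in at most $2^nn^K$ ways. The total number of occurrences of these letters in these rows has mean at least $Ka^2/(2t+4)$, which exceeds $2K\Lambda$. By \eqref{eq:chernoff}, it is at most $K\Lambda$ with probability at most $e^{-Ka^2/(16t+32)}$.

For (T4), fix $x$ and $D$, in $n^{O(1)}$ ways, and condition on a row $x$ as in the hypothesis. All but at most $2t+1$ elements of $A\setminus\{x\}$ can be arranged in disjoint pairs $\{v,v'\}$ with $xv=xv'$. Let $Y_1$ count the entries from $D$ in the unpaired rows other than $x$. Let $Y_2$ count the choices of a pair and a position $w$ for which $vw$ and $v'w$ both lie in $D\cup A$. If $D$ is closed, its letters occur at most $n+Y_1+2Y_2$ times in the table. Each $Y_i$ is a sum of independent indicators with mean $O(n)$, so \eqref{eq:chernoff} gives
$$\Prob(Y_i\ge\Lambda/8)\le\big(O(\omega/\log n)\big)^{\Lambda/8}=n^{-(1+o(1))\omega n/8}.$$
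Since $n+3\Lambda/8\le\Lambda$ and $\omega\to\infty$, this suffices for any fixed $K$.

For (T5), at most $n^st!$ permutations preserve $A$ and move exactly $s$ generators. If such a $\pi$ preserves the table, then one row in each cycle determines the other rows in that cycle. At least $s/2$ rows are determined in this way, so the failure probability is at most $t!\sum_{s>K}(nt^{-a/2})^s$.

Lemma~\ref{lem:transfer} with $p=n^{-15n}$ now shows that at most $2n^{-10n}M_n$ semigroups are not tame. Each has at most $n!\le n^n/2$ automorphisms, which proves the first claim. If $S$ is tame, the stabiliser of the set $A$ has index at most $2^n$ in $\Aut S$. It acts faithfully on $A$, so it has order $n^{O(1)}$ by (T5). This proves \eqref{eq:weight}.
\end{proof}

We fix this $K$ and turn to the structure of tame semigroups. Let $H$ be the set of heavy letters and $E$ the set of light ones. Then $|E|\le K$ by (T3). A line is \emph{poor} if it contains at most $\log n$ distinct letters. By (T2), the lines of a typical generator are neither poor nor neutral. In particular, there are at most $K$ poor rows and at most $K$ poor columns. A line that is not poor has a heavy letter in a typical position, because $\log n>2K$.

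\begin{lemma}\label{lem:structure}
Every tame semigroup has a letter $z$ for which the following statements and their duals hold for all $x,v\in A$.
\begin{enumerate}
\item If row $x$ is not neutral, then $xH=\{\alpha(x)\}$, and $xv=v$ implies that row $v$ is poor.
\item If row $x$ is neutral, then so is column $x$, and both are poor. In this case we call $x$ neutral. If in addition $xv\in H\cup\{x\}$, then row $v$ is poor.
\item If row $x$ is not poor, then $xH=\{z\}$.
\item If neither $x$ nor $v$ is neutral and $xv$ is a generator, then both lines of that generator are poor.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:alpha} we have $|D_x|\le4K\le t/2$. So $D_x$ is closed, and in fact $|D_x|\le K$. If $xv=v$, then $x(vw)=vw$ for all $w$. Every letter in row $v$ then lies in $D_x\cup\{\alpha(x)\}$, and this row is poor. Hence there are at most $K$ such $v$, and (T4) gives $D_x\subseteq E$.

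We write the dual statement as $Hy=\{\beta(y)\}$. If $x$ and $y$ are typical, then more than $a/2$ generators $v$ have $xv,vy\in H$, by (T2). For these,
\begin{equation}\label{eq:z}
\alpha(x)=x(vy)=(xv)y=\beta(y).
\end{equation}
Thus $\alpha$ and $\beta$ take a common value $z$ on the typical generators. The factors in $z=xvy$ can be chosen to avoid any given generator, so $z$ is a letter.

(2) If $xv=v$, then left multiplication by $x$ fixes every entry of row $v$. By (T3), there is therefore a set $F$ of at most $K$ letters such that $xb=b$ for $b\in B\setminus F$. So for all $v,w\in A$,
\begin{equation}\label{eq:neutral}
(xv)w=vw\quad\text{whenever }vw\in B\setminus F.
\end{equation}
If $xv\in H$, the left side equals $z$ for typical $w$, and row $v$ is poor. If $v,v'$ are typical and $xv=xv'$, then their rows agree in more than $a/2$ positions by \eqref{eq:neutral} and (T2), so $v=v'$. Hence $v\mapsto xv$ maps the typical generators with $xv\ne v$ injectively into $E\cup\{x\}$. It follows that $xv=v$ for all but at most $2K+1$ generators $v$. In particular, row $x$ contains at most $2K+1$ distinct letters and is poor. If $xv=x$, then \eqref{eq:neutral} shows that row $v$ contains at most $3K+1$ distinct letters, so it is poor too.

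For every $u\in A$ we now have $(ux)v=uv$ for all $v$ outside a fixed set of at most $2K+1$ generators. So $ux\in H$ forces row $u$ to be poor, and $ux=u'x$ for typical $u,u'$ forces $u=u'$. As before, $ux=u$ for all but at most $2K+1$ generators $u$. Thus column $x$ is neutral and poor.

(3) By (2), row $x$ is not neutral. Choose a typical $v$ with $xv\in H$, and then a typical $y$ with $vy\in H$. The computation \eqref{eq:z} gives $\alpha(x)=z$.

(4) By duality we may assume that $xv=v$. Row $v$ is poor by (1). The entries of column $v$ are $uv=(ux)v$. If $ux\in H$, the entry is $\beta(v)$. The case $ux\in E\cup\{x\}$ gives at most $K+1$ values. Finally, $ux=u$ holds for at most $K$ generators $u$, by the dual of (1). So column $v$ is poor.
\end{proof}

Define the \emph{defect} of a tame semigroup to be $2|E|+\rho$, where $\rho$ is the number of poor lines. Each unit of defect costs a factor of about $n^{-n}$.

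\begin{lemma}\label{lem:defect}
For $1\le j\le9$, the semigroups that are not tame or have defect at least $j$ have total weight at most $n^{-jn+o(n)}M_n$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:kappa} and~\ref{lem:tame}, it is enough to prove this bound for the number of tables of tame semigroups with defect at least $j$. There are $e^{O(n)}$ ways to choose $A$, $E$ and the set of poor lines. Each of the $\rho\le2K$ poor lines can be filled in at most $(t+1)^{\log n}(\log n+2)^a=n^{o(n)}$ ways.

There remain $N\le a^2-\rho a+\rho^2$ cells. By Lemma~\ref{lem:structure}(4), the product of two typical generators is a letter. So at most $2Kn+K\Lambda\le y:=(K+1)\Lambda$ cells contain something other than a heavy letter. Put $h=|H|$ and $\mu=(K+2)a^2/h=\Theta(n\log n)$, and note that $y\le\mu$. The number of ways to fill the remaining cells is at most
$$\sum_{i\le y}\binom Ni(K+2)^ih^{N-i}\le h^N\sum_{i\le y}\frac{\mu^i}{i!}\le h^N\Big(\frac{e\mu}{y}\Big)^y=h^Ne^{O(\Lambda\log\omega)}=h^Nn^{o(n)}.$$
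Since $a+h=n-|E|$, we have $h^{a^2}\le M_{n-|E|}$. Lemma~\ref{lem:M} now gives $h^N\le n^{-(2|E|+\rho)n+o(n)}M_n$.
\end{proof}

It remains to identify the automorphisms that matter. A \emph{symmetry} of a map $f:A\times A\to B$ is a pair $(\pi,\tau)$ of permutations of $A$ and $B$ such that $\pi\ne\mathrm{id}$ and $f(\pi x,\pi y)=\tau f(x,y)$ for all $x,y$. It is a \emph{twin swap} if $\pi$ is a transposition and $\tau=\mathrm{id}$. Twin swaps play the part that cherries play in \cite{kw}.

\begin{lemma}\label{lem:sym}
Let $|A|=a$ and $|B|=t=\Theta(n/\log n)$, with $a+t\in\{n-1,n\}$. A given twin swap is a symmetry of exactly $t^{(a-1)^2+1}$ maps $f$. At most $n^{-3n+o(n)}M_{a+t}$ maps have a symmetry that is not a twin swap. Consequently, at most $n^{-2n+o(n)}M_{a+t}$ maps have a symmetry.
\end{lemma}

\begin{proof}
Suppose that $\pi$ moves $s$ points. It fixes $(a-s)^2$ cells of $A\times A$, so it has at most $a^2-s(a-s/2)$ cycles on cells, with equality for $s=2$. A map with the symmetry $(\pi,\tau)$ is determined by one value on each cycle, and these values are arbitrary if $\tau=\mathrm{id}$. This proves the first claim. Symmetries with $s\ge3$ account for at most
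$$t!\sum_{s=3}^an^st^{a^2-s(a-s/2)}\le n^{-3n+o(n)}t^{a^2}$$
maps, since $s(a-s/2)\ge3a-18$ for $3\le s\le6$ and $s(a-s/2)\ge sa/2$ in general. If $s=2$ and $\tau\ne\mathrm{id}$, the fixed cells must contain fixed points of $\tau$. This case accounts for at most
$$n^2\,t!\,(t-2)^{(a-2)^2}t^{2a-2}\le n^{2n+o(n)}M_{a+t-4}=n^{-6n+o(n)}M_{a+t}$$
maps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first note that
\begin{equation}\label{eq:nil}
\text{a tame semigroup with $E=\emptyset$ and $AA\subseteq B$ is $3$-nilpotent.}
\end{equation}
Indeed, no line is neutral, and \eqref{eq:z} holds for all $x,v,y\in A$. Hence $AB=\{z\}$, and every product of three or more generators equals $z$.

By parts (2) and (4) of Lemma~\ref{lem:structure}, a table in which some entry is a generator has at least two poor lines. So every tame semigroup of defect at most $1$ is $3$-nilpotent. By Lemma~\ref{lem:defect}, the semigroups that are not both tame and $3$-nilpotent have weight at most $n^{-2n+o(n)}M_n$.

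In a $3$-nilpotent semigroup $S$, the only minimal generating set is $S\setminus SS$. A nontrivial automorphism therefore gives a symmetry of the table. By Lemma~\ref{lem:sym} and \eqref{eq:weight}, the tame $3$-nilpotent semigroups that are not rigid also have weight at most $n^{-2n+o(n)}M_n$.

Let $R_n$ be the number of rigid $3$-nilpotent elements of $\Sg_n$. Together with \eqref{eq:notfull}, these bounds show that each of $n!s_n$, $\sigma_n$ and $L_n$ lies between $R_n$ and $R_n+n^{-2n+o(n)}M_n$. All three are at least $M_n$, so the asymptotic formulas follow. Moreover, each of the three measures becomes uniform on the rigid $3$-nilpotent classes after conditioning on an event of probability at least $1-n^{-2n+o(n)}$. (For $\nun_n$, this event includes that the triple is full.) This bounds the total variation distances. The last assertion follows on dividing \eqref{eq:weight} by $n!s_n\ge\sigma_n\ge M_n$.
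\end{proof}

\section{Consequences of the main theorem}\label{sec:conseq}

Properties of random triples now pass to random semigroups. We begin with the number of elements that are products.

\begin{corollary}
There are integers $t_n\sim n/(2\log n)$ such that, under both $\nuu_n$ and $\nul_n$, we have $|SS|\in\{t_n,t_n+1\}$ with probability tending to $1$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main} and \eqref{eq:notfull}, it suffices to show that two consecutive terms make up almost all of $L_n$. By Lemma~\ref{lem:M}, only terms with $t\sim n/(2\log n)$ matter. In this range,
$$\phi''(t)=2\log t-\frac{4(n-t)}t-\frac{(n-t)^2}{t^2}\sim-4\log^2n.$$
The sequence $t\binom nt$ is log-concave, so the ratio of consecutive terms decreases at each step by a factor of at least $e^{3\log^2n}$. Hence the largest term and its larger neighbour dominate the sum.
\end{proof}

In the tables of small semigroups, a semigroup is usually identified with its dual.

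\begin{corollary}
Up to isomorphism and anti-isomorphism, there are $\frac{L_n}{2\,n!}\big(1+O(n^{-2n+o(n)})\big)$ semigroups of order $n$.
\end{corollary}

\begin{proof}
An anti-automorphism $\pi$ of a $3$-nilpotent semigroup permutes the cells of its table by $(x,y)\mapsto(\pi y,\pi x)$. At most $a$ cells are fixed, so at most $t^{(a^2+a)/2}$ tables are compatible with $\pi$. Hence at most $n^{O(n)}M_n^{1/2}$ elements of $\Sg_n$ are $3$-nilpotent and self-dual. By Theorem~\ref{thm:main}, the self-dual classes form a proportion of at most $n^{-2n+o(n)}$ of all classes.
\end{proof}

The next corollary concerns monoids, whose number was studied by Koubek and R\"odl \cite{kr}.

\begin{corollary}\label{cor:monoid}
Up to isomorphism, there are $s_{n-1}\big(1+O(n^{-2n+o(n)})\big)$ monoids of order $n$. Almost all of them are obtained by adjoining an identity to a $3$-nilpotent semigroup.
\end{corollary}

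\begin{proof}
In a finite monoid, the non-units are closed under multiplication. So exactly $s_{n-1}$ classes of monoids have a trivial group of units. Now consider a tame monoid. Multiplication by a unit is injective. By Lemma~\ref{lem:structure}(3), a unit is therefore not a heavy letter, and by Lemma~\ref{lem:structure}(1), a unit that is a generator is neutral. Each unit thus contributes $2$ to the defect. By Lemma~\ref{lem:defect}, the monoids with at least two units form at most $n^{-4n+o(n)}M_n/n!=n^{-2n+o(n)}s_{n-1}$ classes.
\end{proof}

\begin{corollary}
Up to isomorphism, there are $s_{n-1}\big(1+O(n^{-2n+o(n)})\big)$ categories with $n$ morphisms. Almost all of them have a single object.
\end{corollary}

\begin{proof}
Adjoin an element $\infty$ to the morphisms, and let it be the value of every product that is not defined in the category. This gives a semigroup of order $n+1$ with zero $\infty$, from which the category can be recovered.

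Suppose that this semigroup is tame. By (T2), we can choose the factors in \eqref{eq:z} so that $xv,vy\in H\setminus\{\infty\}$. Then $x,v,y$ are composable, so $z\ne\infty$. A heavy letter $b$ satisfies $bw=z$ for typical $w$. But if $e$ is $\infty$ or an identity morphism, then $ew\in\{w,\infty\}$, so $e$ is not a heavy letter. Since $ee=e$, Lemma~\ref{lem:structure} shows that $e$ is a light letter or a generator with two poor lines. Two objects therefore force a defect of at least $6$.

By Lemma~\ref{lem:defect}, the categories with more than one object form at most
$$n^{-6n+o(n)}M_{n+1}/(n+1)!=n^{-2n+o(n)}s_{n-1}$$
classes. The others are counted by Corollary~\ref{cor:monoid}.
\end{proof}

\section{The number of exceptional semigroups}\label{sec:exc}

Adjoining an identity or a new zero is the obvious way to destroy $3$-nilpotency. It is far more common, however, for one generator to have a nonzero cube, as in the following construction.

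Split $[n]$ into sets $A$, $H$ and $\{e\}$. Choose $z\in H$, a nonempty set $X\subseteq A$, and an element $c\in(H\setminus\{z\})\cup\{e\}$. For $x,y\in X$, put
$$xy=e,\qquad xe=ex=c.$$
Give the other products of two elements of $A$ arbitrary values in $H$. If $c=e$, put $ee=e$. Let all remaining products be $z$.

To check associativity, consider a product of three elements with either bracketing. It equals $z$ if some factor lies outside $X\cup\{e\}$, and it equals $c$ if all factors lie in $X$. In the remaining case it equals $e$ if $c=e$, and $z$ if $c\ne e$. We call the result a \emph{block semigroup}. It is never $3$-nilpotent. It is $4$-nilpotent if $c\ne e$, and it is not nilpotent if $c=e$.

\begin{theorem}\label{thm:exc}
Among the isomorphism classes of semigroups of order $n$:
\begin{enumerate}
\item The number that are not $3$-nilpotent is asymptotic to $ns_{n-1}$. Almost all of these are block semigroups with $|X|=1$ and $c\ne e$.
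\item The number that are not nilpotent is asymptotic to $2s_{n-1}\log n$. Almost all of these are block semigroups with $|X|=1$ and $c=e$.
\item The number that are not rigid is asymptotic to $n^2s_{n-1}/(2\log n)$. Almost all of these are $3$-nilpotent, with a twin swap as their only nontrivial automorphism.
\end{enumerate}
Moreover, the expansions \eqref{eq:second} hold, and
$$d(\nuu_n,\nul_n)\sim\frac{n^2}{4\log n}\cdot\frac{s_{n-1}}{s_n}=n^{-2n+o(n)}.$$
\end{theorem}

For the proof, we classify the tame semigroups of small defect.

\begin{lemma}\label{lem:class}
Let $S$ be tame, of defect at most $2$, and not $3$-nilpotent. Then there is an element $e$ such that, with $A'=A\setminus\{e\}$, the set $[n]$ is the disjoint union of $A'$, $H$ and $\{e\}$, and one of the following holds.
\begin{enumerate}
\item[(a)] $S'=A'\cup H$ is a $3$-nilpotent subsemigroup with $S'S'=H$, and $e$ is an identity of $S$.
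\item[(b)] $S'$ is as in \textup{(a)} and has zero $z$, and each of $eS'$, $S'e$ and $\{ee\}$ equals $\{e\}$ or $\{z\}$.
\item[(c)] $A'A'=H$, $A'H=\{e\}$, and $A'e=\{z'\}$ for some $z'\in H$.
\item[(d)] $S$ is a block semigroup with parts $A'$, $H$ and $\{e\}$, and $A'A'=H\cup\{e\}$.
\end{enumerate}
In each case, every automorphism of $S$ fixes $e$ and preserves $A'$.
\end{lemma}

\begin{proof}
In this proof, (1)--(4) refer to Lemma~\ref{lem:structure} and its dual.

Suppose first that some entry of the table is a generator. If there is a neutral generator, call it $e$. Otherwise let $e$ be a generator that occurs in the table. By (2) or (4), both lines of $e$ are poor. Hence $B=H$, no other line is poor, and no other generator is neutral. By (3) and (4),
$$A'A'\subseteq B,\qquad A'B=BA'=\{z\}.$$
Every letter occurs in $A'\times A'$, because $\Lambda>2n$. So $A'$ generates $S'=A'\cup B$, which is $3$-nilpotent with zero $z$.

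If $e$ is neutral, then (2) gives $ev=ve=v$ for all $v\in A'$. The product $ee$ is not a letter, since $(ee)v=v\ne z$. Thus $ee=e$, and we are in case (a).

If $e$ is not neutral, then $eA'\subseteq B\cup\{e\}$ by (4). Suppose that $ew=e$ for some $w\in A'$. Then $ey=e(wy)=\alpha(e)$ for all $y\in A'$, and taking $y=w$ shows that $eS'=\{e\}$. Suppose instead that $eA'\subseteq B$. Then $\alpha(e)=e(wy)=(ew)y=z$ for $w,y\in A'$, so $AB=\{z\}$. Since $e$ occurs in the table but not in $eA'$, we have $e=xe$ for some $x\in A$. Hence $ew=x(ew)=z$ for all $w\in A'$, and $eS'=\{z\}$. The dual argument applies to $S'e$. Finally, if $ee\ne e$, then $ee\in B$, and $e=ev$ or $e=ve$ for some $v\in A'$. So $ee$ equals $(ee)v$ or $v(ee)$, which is $z$. This is case (b).

Now suppose that $AA\subseteq B$. By \eqref{eq:nil} and the bound on the defect, there is exactly one light letter $e$, and no line is poor. Thus $A'=A$ and $AH=HA=\{z\}$. Given $u,w\in A$, choose $y\in A$ with $yw\in H$, and then $v\in A$ with $vy\in H$. We obtain
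$$zw=\big(u(vy)\big)w=u\big(v(yw)\big)=uz.$$
So $Az=zA=\{z'\}$ for some element $z'$. Like $z$, it is a product of generators that can avoid any given generator, so it is a letter.

Assume that $z=e$. Then $z'\ne z$, since otherwise $AB=\{z\}$ and $S$ would be $3$-nilpotent. So $z'\in H$. If $xy=e$ for generators $x,y$, then choosing $w$ with $yw\in H$ gives $z'=ew=x(yw)=z$, a contradiction. Hence $AA=H$, and we are in case (c).

Assume finally that $z\in H$, so that $z'=z$ is a zero of $S$. Some product $uvw$ of generators differs from $z$, and this requires $uv=vw=e$. So $e$ occurs in the table, and the sets
$$X=\{w\in A: ew\ne z\},\qquad X'=\{u\in A: ue\ne z\}$$
are nonempty. If $xy=e$ and $w\in X$, then $x(yw)=ew\ne z$, and therefore
\begin{equation}\label{eq:spread}
yw=e\quad\text{and}\quad xe=ew.
\end{equation}
In particular $x\in X'$, and dually $y\in X$. So $e$ occurs only in $X'\times X$. Applying \eqref{eq:spread} to the product $yw=e$ gives $ww'=e$ for all $w,w'\in X$. Hence $X\subseteq X'$, and dually $X'\subseteq X$. Thus $e$ occupies exactly the cells of $X\times X$. By \eqref{eq:spread}, the products $xe$ and $ex$ with $x\in X$ have a common value $c\ne z$.

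For $x\in X$ we have $c=x^3$, so $c$ is a letter or $c=x$. In the latter case $xw=x(ew)=z$ for all $w\in A\setminus X$, and row $x$ would be poor. So $c$ is a letter. The left multiplications by the generators are now those of a block semigroup, which gives (d).

For the last assertion, note that in case (a) the element $e$ is the identity and $A'=S'\setminus S'S'$. In the other cases, $A'=S\setminus SS$. In (b) and (c), $e$ is the only element outside $A'\cup A'A'$. In (d), $z$ is the zero, and $e$ is the only element of $SS$ with $eS\ne\{z\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exc}]
Call a set of semigroups \emph{negligible} if its weight is at most $n^{-3n+o(n)}M_n$. This is $o(L_{n-1})$ by Lemma~\ref{lem:M}. By \eqref{eq:weight}, it is enough for the cardinality of the set to satisfy such a bound. The semigroups that are not tame or have defect at least $3$ are negligible, by Lemma~\ref{lem:defect}.

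Consider a semigroup as in Lemma~\ref{lem:class}. Let $f:A'\times A'\to H$ be its multiplication on $A'$, with $e$ replaced by $z$ in case (d). The semigroup is determined by $f$ and $e^{O(n)}$ further choices. A nontrivial automorphism moves an element of $A'$, because $A'\cup\{e\}$ generates, so it gives a symmetry of $f$. By Lemma~\ref{lem:sym}, at most $n^{-2n+o(n)}M_{n-1}$ of these semigroups are not rigid, and they are negligible.

In cases (a), (b) and (c), the semigroup is determined by $e$, a triple on $[n]\setminus\{e\}$, and one of $1+8+1$ rules. In case (c) the triple is $(H,z',f)$. These cases therefore contribute at most $10nL_{n-1}$ semigroups.

Next we count the data that define a block semigroup, apart from the choice of $c$. With $h=|H|$ and $a=n-1-h$, their number is
$$n\sum_h\binom{n-1}{h}h^{1+a^2}\sum_{j\ge1}\binom aj h^{-j^2},$$
where $j=|X|$. The inner sum is at most $2^n$, so by Lemma~\ref{lem:M} only $h\sim n/(2\log n)$ matters. In this range the term $j=1$ is $a/h\sim2\log n$, and the other terms add up to at most $\sum_{j\ge2}(a/h^2)^j=o(1)$. For $j=1$, all but a proportion of at most $h(1-1/h)^{a^2-1}=o(1)$ of the choices satisfy $AA\supseteq H$. For such choices the data can be recovered from the semigroup, as at the end of the previous proof. There are $h-1$ choices of $c\ne e$. Hence the numbers of block semigroups with $c\ne e$ and with $c=e$ are asymptotic to
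\begin{equation}\label{eq:block}
n^2L_{n-1}\qquad\text{and}\qquad 2nL_{n-1}\log n,
\end{equation}
respectively, and in both cases almost all have $|X|=1$.

Both quantities are of larger order than $10nL_{n-1}$. So the first gives the asymptotic number and weight of the semigroups that are not $3$-nilpotent. The second does the same for those that are not nilpotent. Dividing by $n!$ and using $s_{n-1}\sim L_{n-1}/(n-1)!$ proves (1) and (2). Together with \eqref{eq:notfull}, we also obtain the expansion of $\sigma_n$ in \eqref{eq:second}.

We turn to automorphisms. By what we have shown and Lemma~\ref{lem:sym}, outside a negligible set every semigroup that is not rigid is tame and $3$-nilpotent, and all its nontrivial automorphisms are twin swaps. A product of two distinct transpositions is neither trivial nor a transposition, so the automorphism group then has order $2$. The number of pairs consisting of a triple and a twin swap of its map is, with $a=n-t$,
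$$\sum_t\binom nt\,t\binom a2t^{(a-1)^2+1}=\frac n2\sum_t(a-1)t\cdot\binom{n-1}{t}t^{1+(n-1-t)^2}\sim\frac{n^3}{4\log n}L_{n-1}.$$
Again only $t\sim n/(2\log n)$ matters. In this range the triple is full for all but a proportion of at most $t(1-1/t)^{(a-1)^2+1}=o(1)$ of the pairs. A negligible set of semigroups contributes at most its weight to the number of pairs with a full triple. It follows that
\begin{equation}\label{eq:excess}
n!s_n-\sigma_n=\sum_{S\in\Sg_n}\big(|\Aut S|-1\big)\sim\frac{n^3}{4\log n}L_{n-1},
\end{equation}
and the weight of the semigroups that are not rigid is asymptotically twice as large. This proves (3) and the expansion of $s_n$ in \eqref{eq:second}.

Finally, write $n!s_n/\sigma_n=1+\delta_n$, so that $0\le\delta_n=o(1)$. The class of $S$ has probability $(1+\delta_n)/(s_n|\Aut S|)$ under $\nul_n$. This is at least $1/s_n$ exactly when $S$ is rigid. Hence $d(\nuu_n,\nul_n)$ equals $\delta_n$ times the proportion of rigid classes, and \eqref{eq:excess} gives the stated formula.
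\end{proof}

\begin{remark}
Although Theorem~\ref{thm:exc} is only asymptotic, its families are already visible in the computed data. The dominant term of $L_9$ has six generators and three letters. Relative to this term, block semigroups of order $10$ contribute a factor $3\sum_{j\ge1}\binom6j3^{-j^2}\approx6.56$. Seven of the ten rules in cases (a)--(c) give semigroups that are not $3$-nilpotent. This suggests about $13.56$ exceptional semigroups of order $10$ for each $3$-nilpotent semigroup of order $9$. The counts up to isomorphism and anti-isomorphism in \cite{djkk,dm} give a ratio of about $13.57$.
\end{remark}

\end{document}
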